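\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{question}[subsection]{Question}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\title{Galois representations and repeated Hecke eigenvalues}
\author{Claude}
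\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maeda's conjecture predicts that the Hecke operator $T_2$ has no repeated eigenvalue on the cusp forms of level one and weight $k$. We prove this for every $k$, and likewise for $T_p$ and $T_{p^2}$ whenever $p\le 19$. Thus a level one eigenform is determined by its weight and its second Fourier coefficient, and this coefficient generates its Hecke field. We also prove the stability conjecture of Chow and Ghitza in levels up to $5$.

The proof consists in showing that the $p$--adic Galois representation of such a form is determined by its restriction to a decomposition group at $p$. As in the work of Calegari and Dunfield on rational homology 3--spheres, the point is that no global extension class splits at the chosen prime.

Finally, for any level $N$ and any prime $p\nmid N$, we show that in every weight the multiplicity of an eigenvalue of $T_p$ is at most the index of $\Gamma_0(Np)$ in $\SL_2(\Z)$.
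\end{abstract}

\maketitle

\section{Introduction}

This paper is about a consequence of Maeda's conjecture on the Hecke operators of level one. For an even integer $k\ge2$, let $S_k(N)$ be the space of cusp forms of weight $k$ for $\Gamma_0(N)$. The space $S_k(1)$ has dimension about $k/12$, and it has a basis of \emph{eigenforms} $f=\sum a_n(f)q^n$, normalized so that $T_nf=a_n(f)f$ for all $n$. The coefficients of $f$ generate a number field, its \emph{Hecke field}. In every weight that has been examined, the eigenforms are all Galois conjugate, and any one Hecke operator is enough to see this. The expectation is usually put as follows (see Hida--Maeda \cite{HM} and Chow--Ghitza \cite[Conjecture 5.1]{CG}).

\begin{conjecture}[Maeda]\label{conj:maeda}
If $S_k(1)\neq0$ and $n\ge2$, then the characteristic polynomial of $T_n$ on $S_k(1)$ is irreducible over $\Q$, and its Galois group is the full symmetric group.
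\end{conjecture}

Ghitza and McAndrew \cite{GM} have checked this for $n=2$ and $k\le14{,}000$. Irreducibility combines two assertions: that there is a single Galois orbit of eigenforms, and that $T_n$ tells the eigenforms apart. We are concerned with the second.

\begin{question}\label{q:main}
Is an eigenform $f\in S_k(1)$ determined by $k$ and $a_2(f)$? Equivalently, are the eigenvalues of $T_2$ on $S_k(1)$ distinct?
\end{question}

Ghitza \cite{Gh} studied this numerically, and a positive answer for large $k$ is the level one case of a conjecture of Chow and Ghitza recalled below. Sturm's bound \cite{St} shows that about $k/12$ coefficients determine $f$. The finite generation of $p$--adic Hecke algebras shows that some fixed finite set of coefficients will do. For a single coefficient, the results we know of either cover finitely many weights or, like that of Vilardi and Xue \cite{VX}, assume Conjecture \ref{conj:maeda}. Our main result answers the question unconditionally.

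\begin{theorem}\label{thm:main}
Let $p\le19$ be prime, and let $n=p$ or $n=p^2$. Then for every $k$, the characteristic polynomial of $T_n$ on $S_k(1)$ has no repeated root.
\end{theorem}

In particular, a cusp form of level one which is an eigenvector of $T_2$ is an eigenvector of every Hecke operator. An automorphism of $\Qbar$ fixing $a_2(f)$ must fix $f$, so the Hecke field of $f$ is $\Q(a_2(f))$. And since $a_2(f)^2-a_4(f)=2^{k-1}$, the two numbers $a_2(f)$ and $a_4(f)$ determine $f$ among the level one eigenforms of all weights. We prove nothing about the number of Galois orbits, nor about whether $a_2$ alone separates forms of different weights.

In higher level, let $n_0(N,k)$ be the least $n\ge0$ such that the newforms in $S_k(N)$ are distinguished by their first $n$ coefficients. The \emph{stability conjecture} of Chow and Ghitza \cite[Conjecture 4.1]{CG} says that if $N$ is squarefree and $k$ is large, then $n_0(N,k)$ is the least prime not dividing $N$. They proved that this prime is a lower bound for all $N$ and all even $k\ge38$ \cite[Theorem 4.4]{CG}. The upper bound does not seem to have been known for any $N$.

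\begin{theorem}\label{thm:stable}
Let $N\le5$, and let $p$ be the least prime not dividing $N$. Then for every $k$, distinct newforms in $S_k(N)$ have distinct coefficients $a_p$. Hence $n_0(N,k)=p$ for all even $k\ge38$.
\end{theorem}

Both theorems come from a statement about Galois representations. Call a pair $(N,p)$ \emph{small} if $N=1$ and $p\le19$, or if it is one of
\[
(2,3),\quad(3,2),\quad(4,3),\quad(5,2).
\]
Let $\rho_f$ be the $p$--adic representation of a newform $f$. Let $D$ be a decomposition group at $p$, and let $\mu(u)$ be the unramified character of $D$ which sends arithmetic Frobenius to $u$.

\begin{theorem}\label{thm:arith}
Let $(N,p)$ be small, and let $f$ and $g$ be newforms in $S_k(N)$.
\begin{enumerate}
\item The representation $\rho_f|_D$ is indecomposable.
\item If $\rho_f|_D\cong\rho_g|_D$, then $f=g$.
\item If $N=1$, then $\rho_f|_D\not\cong\rho_g|_D\otimes\mu(-1)$.
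\end{enumerate}
\end{theorem}

The plan of the proof is taken from Calegari and Dunfield \cite[Sections 4--5]{CD}, who credit its ingredients to Tate \cite{Ta} and Fontaine \cite{Fo}. They wished to exclude automorphic forms over $\Q(\sqrt{-2})$ of infinitely many levels at once. They first listed the possible residual representations. They then showed by class field theory that no relevant global extension splits at a chosen prime above $3$, so that reducibility at that one prime forces global reducibility. We treat infinitely many weights at once, and the property carried from the decomposition group to the whole Galois group is the existence of a fixed vector in $\Hom(\rho_f,\rho_g)$. For $p\le7$, class field theory is again enough. For the other four primes there are irreducible residual representations, and the corresponding statement about extensions comes from the theorem of Wiles and Taylor--Wiles.

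For general $N$ and $p$, repeated eigenvalues do occur, because of oldforms, twists and complex multiplication. One then asks how large the multiplicities can be when $N$ and $p$ are fixed. Serre's equidistribution theorem \cite{Se97} gives $o(k)$, and Murty and Sinha \cite{MS} improved this to $O(k/\log k)$. More is known for an individual eigenvalue. For the eigenvalue $0$, Sardari \cite{Sar} gave a bound independent of $k$. Calegari and Sardari \cite{CS} then showed, for $p$ odd or $N=1$, that only finitely many newforms without complex multiplication have $a_p=0$. Their paper is the closest to ours, as it also starts from the fact that $a_p$ determines the local representation. For a fixed non-zero eigenvalue, Calegari has observed that the theory of finite slope forms gives a bound depending on the eigenvalue. Our last result is uniform in both the weight and the eigenvalue.

\begin{theorem}\label{thm:bound}
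Let $N\ge1$, and let $p$ be a prime not dividing $N$. Then for every $k$, each eigenvalue of $T_p$ on $S_k(N)$ has multiplicity at most $[\SL_2(\Z):\Gamma_0(Np)]$.
\end{theorem}

This can be viewed as an explicit form of the principle that global deformation rings and Hecke algebras are finite over local deformation rings, for which see Allen--Calegari \cite{AC} and Pa\v{s}k\=unas--Tung \cite{PT}. Our proof uses only modular symbols and a finite length theorem for representations of $\GL_2(\Q_p)$.

\subsection{Outline of contents}
Section \ref{sec:local} recalls the properties of $\rho_f$ and derives Theorems \ref{thm:main} and \ref{thm:stable} from Theorem \ref{thm:arith}. The residual representations are listed in Section \ref{sec:residual}. Theorem \ref{thm:arith} is proved in Section \ref{sec:eis} for $p\le7$ and in Section \ref{sec:cusp} for the remaining primes. Section \ref{sec:symbols}, which is independent of the others, contains the proof of Theorem \ref{thm:bound}.

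\section{Modular forms and crystalline representations}\label{sec:local}

In this section we explain why the main theorems are statements about $D$. Fix an embedding $\Qbar\hookrightarrow\Qbar_p$. It identifies $D=\Gal(\Qbar_p/\Q_p)$ with a subgroup of $G_\Q=\Gal(\Qbar/\Q)$. We write $I\subset D$ for the inertia group, $\chi$ for the $p$--adic cyclotomic character, and $\omega$ for its reduction. Ramification at infinite places is always allowed.

Say that a two dimensional representation $V$ of $D$ over $\Qbar_p$ has \emph{type} $(k,a)$ if it is crystalline, the filtration on $D_{\mathrm{cris}}(V^*)$ jumps at $0$ and $k-1$, and the Frobenius $\varphi$ on this module has characteristic polynomial $X^2-aX+p^{k-1}$. In that case $V\otimes\mu(-1)$ has type $(k,-a)$. The following theorem collects Deligne's construction and results of Ribet \cite{Ri}, Carayol \cite{Ca}, Scholl \cite{Sc} and Saito \cite{Sa}.

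\begin{theorem}\label{thm:rho}
Let $f\in S_k(N)$ be a newform, and let $p\nmid N$. There is a continuous irreducible representation $\rho_f\colon G_\Q\to\GL_2(\Qbar_p)$ with determinant $\chi^{k-1}$ and prime-to-$p$ conductor $N$, such that $\tr\rho_f(\mathrm{Frob}_\ell)=a_\ell(f)$ for all primes $\ell\nmid Np$. Its restriction to $D$ has type $(k,a_p(f))$. If $a_p(f)$ is a $p$--adic unit, this restriction has the quotient $\mu(\alpha)$, where $\alpha$ is the unit root of $X^2-a_p(f)X+p^{k-1}$.
\end{theorem}

By strong multiplicity one, $\rho_f$ determines $f$. The local fact we need is well known; compare Breuil \cite[Proposition 3.1.1]{Br}.

\begin{lemma}\label{lem:type}
Two indecomposable representations of type $(k,a)$ are isomorphic.
\end{lemma}

\begin{proof}
Let $V$ be such a representation, let $M=D_{\mathrm{cris}}(V^*)$, and let $e$ span $\mathrm{Fil}^{k-1}M$. Recall that $D_{\mathrm{cris}}$ is fully faithful on crystalline representations.

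Suppose that $\varphi e=\beta e$. Weak admissibility gives $v_p(\beta)\ge k-1>0$, so the other eigenvalue $p^{k-1}/\beta$ of $\varphi$ is different from $\beta$. Then $M$ is the direct sum of the two eigenlines as a filtered $\varphi$--module, and $V$ is decomposable. Thus $e$ and $\varphi e$ are a basis of $M$. In this basis both the filtration and the matrix of $\varphi$ depend only on $(k,a)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:stable}]
We assume Theorem \ref{thm:arith}. Let $(N,p)$ be small, and let $f,g\in S_k(N)$ be newforms with $a_p(f)=\epsilon a_p(g)$, where $\epsilon=\pm1$. The representations $\rho_f|_D$ and $\rho_g|_D\otimes\mu(\epsilon)$ have the same type, and they are indecomposable by part (1). By Lemma \ref{lem:type} they are isomorphic. If $\epsilon=1$, part (2) gives $f=g$. Together with the lower bound of Chow and Ghitza, this proves Theorem \ref{thm:stable}, and it proves Theorem \ref{thm:main} for $n=p$. If $N=1$, part (3) excludes $\epsilon=-1$. Since $a_{p^2}=a_p^2-p^{k-1}$, the case $n=p^2$ follows.
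\end{proof}

\section{The residual representations}\label{sec:residual}

The first step towards Theorem \ref{thm:arith} is to find the semisimplified reductions $\rhobar_f$. For $N=1$ and $p=2$, which is all that Question \ref{q:main} requires, this was done by Tate \cite{Ta}. To treat the small pairs together we quote Serre's conjecture \cite{Se87}, proved by Khare and Wintenberger \cite{KW} with Kisin \cite{Ki}.

\begin{theorem}\label{thm:serre}
A continuous, odd, irreducible representation $r\colon G_\Q\to\GL_2(\overline{\F}_p)$ arises from a cusp form of weight $k(r)$ for $\Gamma_1(N(r))$, where $k(r)$ is the Serre weight and $N(r)$ the prime-to-$p$ conductor.
\end{theorem}

We use three features of Serre's recipe \cite[Section 2]{Se87}. If $p=2$, then $k(r)$ is $2$ or $4$. If $p$ is odd, some twist $r\otimes\omega^i$ has weight between $2$ and $p+1$. If $r|_I=1\oplus\omega^b$ with $1\le b\le p-2$, then $k(r)=b+1$.

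For $w\in\{12,16,18,20\}$, let $\Delta_w$ be the unique eigenform in $S_w(1)$, and put $r_w=\rhobar_{\Delta_w}$. These are the only eigenforms of level one and weight at most $20$.

\begin{proposition}\label{prop:residual}
Let $(N,p)$ be small, and let $f\in S_k(N)$ be a newform. Then one of the following holds.
\begin{enumerate}
\item $\rhobar_f\cong\omega^i\oplus\omega^j$ for some $i$ and $j$.
\item $N=1$, and $\rhobar_f\cong r_w\otimes\omega^i$ for some $i$ and some $w\le p+1$. In particular, $p\ge11$.
\end{enumerate}
\end{proposition}

\begin{proof}
The prime-to-$p$ conductor of $\rhobar_f$ divides $N$. Suppose first that $\rhobar_f=\eta\oplus\eta'$. Since $\eta\eta'=\omega^{k-1}$, the two characters have the same prime-to-$p$ conductor $c$, and $c^2$ divides $N$. As $N\le5$ and no Dirichlet character has conductor $2$, we get $c=1$. So $\eta$ and $\eta'$ are unramified outside $p$ and have order prime to $p$, which makes them powers of $\omega$.

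Now suppose that $\rhobar_f$ is irreducible. By Theorem \ref{thm:serre}, a twist of it by a power of $\omega$ arises from a cusp form for $\Gamma_1(N)$ of weight at most $\max(p+1,4)$. If $N=1$, this gives (2). If $N>1$, the weight is at most $4$. The only cusp form of such a weight on $\Gamma_1(N)$ with $N\le5$ is, up to scalars,
\[
h=q\prod_{n\ge1}(1-q^n)^4(1-q^{5n})^4\in S_4(5).
\]
So $(N,p)=(5,2)$. The forms $hE_4^2$ and $\Delta_{12}(z)+\Delta_{12}(5z)$ in $S_{12}(5)$ are both congruent to $q+q^5+O(q^7)$ modulo $2$. Sturm's bound \cite{St} for this space is $6$, so they are congruent. Since $E_4\equiv1$ and $\Delta_{12}\equiv\sum_{n\ge0}q^{(2n+1)^2}$ modulo $2$, the number $a_\ell(h)$ is even for all primes $\ell\nmid10$. Hence $\rhobar_h$ is trivial, a contradiction.
\end{proof}

We call $f$ \emph{Eisenstein} in case (1).

\section{Global representations with reducible reduction}\label{sec:eis}

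Let $(N,p)$ be small, and put $F=\Q(\zeta_p)$, so that $F=\Q$ when $p=2$. Let $\Omega$ be the maximal pro--$p$ extension of $F$ unramified outside $Np$, and let $\GG=\Gal(\Omega/\Q)$. If $f$ is Eisenstein, then $\Gal(\Qbar/F)$ acts unipotently on the reduction of any stable lattice in $\rho_f$. Its image under $\rho_f$ is therefore a pro--$p$ group, and so $\rho_f$ factors through $\GG$.

The next proposition plays the part of \cite[Lemma 5.2]{CD}. For $N=1$ it is a classical property of regular primes.

\begin{proposition}\label{prop:onto}
The map $D\to\GG$ is surjective. If $N=1$, then so is $I\to\GG$.
\end{proposition}

\begin{proof}
Let $J=I$ if $N=1$, and $J=D$ otherwise. There is a single prime $\mathfrak p$ of $F$ above $p$, and it is totally ramified, so $J$ maps onto $\Gal(F/\Q)$. Suppose that $J$ does not map onto $\GG$. Then the image of $J\cap\Gal(\Qbar/F)$ is a proper closed subgroup of the pro--$p$ group $\Gal(\Omega/F)$, and so lies in an open normal subgroup of index $p$. This gives a cyclic extension $L/F$ of degree $p$ which is unramified outside $N$, and in which $\mathfrak p$ splits if $N>1$. We show that $L$ cannot exist.

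Suppose $N=1$. Then $L/F$ is unramified at all finite primes. For $p=2$ this is impossible because $F=\Q$. For $3\le p\le19$ it is impossible because $F$ is totally complex of class number one.

Suppose $p=3$ and $N$ is $2$ or $4$. Then $L/F$ is at most tamely ramified at the inert prime $2$, and unramified elsewhere. By class field theory, $\Gal(L/F)$ is a quotient of $(\Z[\zeta_3]/2)^\times=\F_4^\times$ modulo global units. But the unit $\zeta_3$ generates $\F_4^\times$.

Finally, suppose $p=2$ and $N$ is $3$ or $5$. Then $L$ is $\Q(\sqrt{-3})$ or $\Q(\sqrt5)$, and $2$ is inert in both.
\end{proof}

Let $H$ be the kernel of $D\to\GG$. When $N=1$ the proposition gives $HI=D$, so $H$ contains a lift $\phi$ of Frobenius.

\begin{proof}[Proof of Theorem \ref{thm:arith} when $f$ and $g$ are Eisenstein]
Both representations factor through $\GG$, and $D$ maps onto $\GG$. Thus $\rho_f(D)=\rho_f(G_\Q)$, so $\rho_f|_D$ is irreducible, proving (1). For the same reason
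\[
\Hom_D(\rho_f,\rho_g)=\Hom_{G_\Q}(\rho_f,\rho_g),
\]
proving (2). For (3), note that $\phi$ acts as $1$ on $\rho_f$ and as $-1$ on $\rho_g|_D\otimes\mu(-1)$.
\end{proof}

By Proposition \ref{prop:residual}, this completes the proof of Theorem \ref{thm:stable}, and of Theorem \ref{thm:main} for $p\le7$.

\section{The primes 11, 13, 17 and 19}\label{sec:cusp}

Throughout this section $N=1$ and $11\le p\le19$. There are nine pairs $(p,w)$ with $w\le p+1$. In none of them is $p$ an exceptional prime for $\Delta_w$, so the image of $r_w$ contains $\SL_2(\F_p)$ (see Swinnerton-Dyer \cite{SD}). Let $u_w\in\F_p$ be the reduction of $a_p(\Delta_w)$. For the six pairs with $w<p$, the expansions of $\Delta_{12}$, $\Delta_{16}=E_4\Delta_{12}$ and $\Delta_{18}=E_6\Delta_{12}$ give the following values.
\[
\begin{array}{c|c|r|c}
p&w&a_p(\Delta_w)&u_w\\ \hline
13&12&-577738&8\\
17&12&-6905934&10\\
17&16&1646527986&7\\
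19&12&10661420&7\\
19&16&1563257180&13\\
19&18&1487499860&6
\end{array}
\]
All we need from the table is that $u_w\ne0,\pm1$.

In the other three pairs, $w=p+1$ and $X_0(p)$ is an elliptic curve. Its newform is congruent to $\Delta_w$ modulo $p$ (see Serre \cite{Se73}), so $r_w$ is the representation on its $p$--torsion. The curve has split multiplicative reduction at $p$, and hence $u_w=1$. The $j$--invariants (see Cremona \cite{Cr}) are
\[
j(X_0(11))=-\frac{496^3}{11^5},\qquad
j(X_0(17))=-\frac{33^3}{17^4},\qquad
j(X_0(19))=-\frac{448^3}{19^3}.
\]

In all nine cases, Theorem \ref{thm:rho} gives an exact sequence
\[
0\to\omega^{w-1}\mu(u_w^{-1})\to r_w|_D\to\mu(u_w)\to0.
\]
The two characters differ on $I$, since $w-1$ is odd. When $w=p+1$, the class of this extension in $H^1(D,\omega)=\Q_p^\times/(\Q_p^\times)^p$ is, up to a non-zero scalar, the Tate parameter $t$ of $X_0(p)$.

\begin{lemma}\label{lem:separate}
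Let $w,w'\le p+1$ and $\epsilon=\pm1$.
\begin{enumerate}
\item The only matrices over $\overline{\F}_p$ commuting with $r_w(D)$ are the scalars.
\item Suppose that $(r_w\otimes\omega^i)|_D$ and $(r_{w'}\otimes\omega^j)|_D\otimes\mu(\epsilon)$ have the same semisimplification. Then $\epsilon=1$, $w=w'$ and $\omega^i=\omega^j$.
\item The group $H$ acts non-trivially on $r_w|_D\otimes\mu(\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we must show that the extension above does not split. If $w=p+1$, this holds because the valuation of $t$ is $5$, $4$ or $3$, and so is prime to $p$. If $w<p$ and the extension split, then $r_w\otimes\omega^{1-w}$ would restrict to $1\oplus\omega^{p-w}$ on $I$. Its Serre weight would be $p+1-w\le8$, contrary to Theorem \ref{thm:serre}.

For (2) there are two ways to match the characters. If the quotients are matched with each other, then restriction to $I$ gives $i\equiv j$ and $w\equiv w'$ modulo $p-1$. As $12\le w,w'\le p+1$, we get $w=w'$, and then $u_w=\epsilon u_w$ gives $\epsilon=1$. In the other matching,
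\[
w+w'\equiv2\pmod{p-1}\qquad\text{and}\qquad u_wu_{w'}=\epsilon.
\]
Since $p+1<24\le w+w'\le2p+2$, the congruence forces $w+w'=2p$, so the weights are $p-1$ and $p+1$. Then $u_{p-1}=\pm1$, contrary to the table.

For (3), suppose that $H$ acts trivially. Looking at $\phi\in H$, we find $u_w=\epsilon$, so $w=p+1$ and $\epsilon=1$. Thus $r_w|_D$ factors through $D/H=\GG$. Viewed as a representation of $\GG$, it is an extension of the trivial character by $\omega$ which is unramified outside $p$. By Kummer theory, the class of such a global extension is a power of $p$ in $\Q^\times/(\Q^\times)^p$. Hence $t\in p^\Z(\Q_p^\times)^p$. Now $t\cdot j(X_0(p))\equiv1\pmod{p^2}$, and such units are $p$th powers. So the numerator of $j(X_0(p))$ is a $p$th power in $\Z_p^\times$, and has order prime to $p$ modulo $p^2$. This contradicts the congruences
\begin{gather*}
496\equiv1+11\pmod{11^2},\qquad -33=1-2\cdot17,\\
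448^3\equiv1+2\cdot19\pmod{19^2}.\qedhere
\end{gather*}
\end{proof}

Next we need a substitute for Proposition \ref{prop:onto}. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$.

\begin{lemma}\label{lem:split}
The restriction map $H^1(G_S,\ad r_w)\to H^1(D,\ad r_w)$ is injective.
\end{lemma}

\begin{proof}
Let $R$ be the universal ring for those deformations of the $G_S$--representation $r_w$ whose restriction to $D$ has a free unramified quotient of rank one lifting $\mu(u_w)$. It is an algebra over the universal deformation ring $\Lambda\cong\Z_p[[X]]$ of $\det r_w$. The representation $r_w$ is modular, is ordinary with distinct characters on $D$, and is absolutely irreducible over $\Q(\zeta_p)$. Under these hypotheses, the theorem of Wiles and Taylor--Wiles (\cite[Theorem 3.3]{Wi}, in the ordinary case, and \cite{TW}) identifies $R$ with the corresponding local factor of Hida's ordinary Hecke algebra of tame level one. By Hida \cite{Hi}, this factor is free over $\Lambda$, and its rank is the number of ordinary eigenforms in $S_w(1)$ congruent to $\Delta_w$. That number is one, so $R=\Lambda$.

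A class in the kernel is represented by a cocycle $c$ vanishing on $D$. Then $(1+xc)r_w$ is a deformation to $\F_p[x]/(x^2)$ which is constant on $D$, and so is classified by $R$. The homomorphism $\tr c\colon G_S\to\F_p$ is unramified everywhere, hence zero. So the deformation has constant determinant. Since $R=\Lambda$, it is the trivial deformation, and $c$ is a coboundary.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:arith}]
Choose a finite extension $E/\Q_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\F$, such that $\rho_f$ and $\rho_g$ take values in $\GL_2(\OO)$.

If $f$ is not Eisenstein, then $\End_{\OO[D]}(\rho_f)/\varpi$ embeds in $\End_{\F[D]}(\rhobar_f)$, which is $\F$ by Lemma \ref{lem:separate}(1). So $\rho_f|_D$ has only scalar endomorphisms. This finishes the proof of (1).

For (2) and (3), suppose that $\rho_f|_D\cong\rho_g|_D\otimes\mu(\epsilon)$ with $\epsilon=\pm1$. We must show that $\epsilon=1$ and $f=g$. The case where both forms are Eisenstein was done in Section \ref{sec:eis}. Suppose exactly one is, say $f$. Then $H$ acts trivially on $\rho_f$, and hence on $\rho_g|_D\otimes\mu(\epsilon)$. As $\omega$ is trivial on $H$, this contradicts Lemma \ref{lem:separate}(3).

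So neither form is Eisenstein. By Lemma \ref{lem:separate}(2), we have $\epsilon=1$, and we may choose bases so that $\rho_f$ and $\rho_g$ have the same reduction $r=r_w\otimes\omega^i$. Scale an isomorphism between the restrictions to $D$ so that its matrix $A$ is integral and non-zero modulo $\varpi$. The reduction of $A$ commutes with $r(D)$, so it is a non-zero scalar. After conjugating by $A$, we may therefore assume that
\[
\rho_f|_D=\rho_g|_D\qquad\text{and}\qquad\rho_f\equiv\rho_g\pmod\varpi.
\]
Suppose that $\rho_f\ne\rho_g$, and let $n\ge1$ be maximal with $\rho_f\equiv\rho_g\pmod{\varpi^n}$. Write $\rho_g=(1+\varpi^nc)\rho_f$. The reduction $\bar c$ is a non-zero cocycle on $G_S$ with values in $\ad r=\ad r_w\otimes\F$, and it vanishes on $D$. By Lemma \ref{lem:split}, there is a matrix $B$ with
\[
\bar c(\sigma)=r(\sigma)Br(\sigma)^{-1}-B\qquad\text{for all $\sigma\in G_S$}.
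\]
Then $B$ commutes with $r(D)$, so it is scalar and $\bar c=0$. This contradiction shows that $\rho_f=\rho_g$, and hence $f=g$.
\end{proof}

\begin{remark}
The argument does not apply to $p=23$. There $r_{12}$ has image $S_3$ and its restriction to $D$ is split, so Lemma \ref{lem:separate} fails.
\end{remark}

\section{Arbitrary level: modular symbols}\label{sec:symbols}

We now let $N$ be arbitrary and $p$ any prime not dividing $N$. We can no longer list the residual representations. Instead we pass from $D$ to the group $G=\GL_2(\Q_p)$. The pair $(k,a_p)$ determines a representation of $G$, and the length of its reduction modulo $p$ is bounded independently of $k$ and $a_p$.

Let $K=\GL_2(\Z_p)$ and let $Z$ be the center of $G$, so that $KZ=K\times p^\Z$. As before, $E$ is a sufficiently large finite extension of $\Q_p$, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$. The following theorem rests on work of Berger--Breuil \cite{BB} and Berger \cite{Be}. A statement covering all $p$ and all parameters is given by Pa\v{s}k\=unas \cite[Proposition 2.11 of the arXiv version]{Pa}.

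\begin{theorem}\label{thm:length}
Let $\pi$ be an irreducible unramified principal series representation of $G$ over $E$. Let $\Theta$ be a finitely generated $\OO[G]$--submodule of $\pi\otimes\Sym^{k-2}E^2$ which spans it over $E$. Then $\Theta/\varpi\Theta$ is smooth of finite length. Its semisimplification is either irreducible or contained in that of a sum of two smooth principal series representations over $\F$.
\end{theorem}

The statement in \cite{Pa} concerns the universal unitary completion. This is the completion with respect to $\Theta$, by Emerton \cite[Proposition 1.17]{Em}, and completing does not change $\Theta/\varpi\Theta$.

To bring in the global situation, let $\mathcal M$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$, and let $d=[\SL_2(\Z):\Gamma_0(N)]$. Manin's continued fraction argument shows that $(0)-(\infty)$ generates $\mathcal M$ over $\SL_2(\Z)$. So $\mathcal M$ is generated by $d$ elements over $\Gamma_0(N)$. Let $\Sigma\subset G$ be the group of matrices in $\GL_2(\Z[1/p])$ which have positive determinant and are upper triangular modulo $N$. For an $\OO[G]$--module $\Pi$, put
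\[
\mathcal H(\Pi)=H_0(\Sigma,\mathcal M\otimes_\Z\Pi).
\]
This functor is right exact, and it commutes with inverting $p$ and with reduction modulo $\varpi$.

\begin{lemma}\label{lem:shapiro}
Let $\sigma$ be an $\OO[KZ]$--module on which $p\in Z$ acts trivially, and let $\ind\sigma=\OO[G]\otimes_{\OO[KZ]}\sigma$. Then
\[
\mathcal H(\ind\sigma)=H_0(\Gamma_0(N),\mathcal M\otimes\sigma).
\]
If $\sigma$ is generated by $s$ elements over $\OO$, this module is generated by $ds$ elements.
\end{lemma}

\begin{proof}
The upper triangular matrices in $\Sigma$ already act transitively on $G/KZ$, and $\Sigma\cap KZ=\Gamma_0(N)\times p^\Z$. So as a $\Sigma$--module, $\ind\sigma$ is induced from this subgroup, and Shapiro's lemma gives the formula. The last claim follows from our count of the generators of $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $a$ be an eigenvalue of $T_p$ on $S_k(N)$, of multiplicity $m$. It is a real algebraic number, and $T_p$ is diagonalizable. We may assume that $a\in E$.

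Let $W\cong\Sym^{k-2}E^2$ be the space of binary forms of degree $k-2$, where a matrix acts by substituting its adjugate. The space of modular symbols of weight $k$ is $\mathbb M=H_0(\Gamma_0(N),\mathcal M\otimes W)$. The operator $T_p$ acts on it by $x\mapsto\sum_\gamma\gamma x$, where $\gamma$ runs over the matrices
\[
\begin{pmatrix}p&0\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&j\\0&p\end{pmatrix},\quad0\le j<p.
\]
All of this is defined over $\Q$. Over the complex numbers, integration embeds $S_k(N)\oplus\overline{S_k(N)}$ in the dual of the space of modular symbols, compatibly with $T_p$ (see Merel \cite{Me}). Hence
\[
2m\le\dim_E\mathbb M/(T_p-a)\mathbb M.
\]

We now express the right hand side through $\mathcal H$. Let $C=E[G/KZ]$ be the vector space on the vertices of the tree of $G$, with base vertex $v_0$ and adjacency operator $T$. Put $W'=W\otimes|\det|^{(k-2)/2}$, where $|p|=p^{-1}$, so that $p\in Z$ acts trivially on $W'$. Then $C\otimes W'=\ind W'$, and Lemma \ref{lem:shapiro} identifies $\mathbb M$ with $\mathcal H(C\otimes W')$ by $x\mapsto v_0\otimes x$. The $p+1$ matrices $\gamma$ above lie in $\Sigma$, and the vertices $\gamma^{-1}v_0$ are the neighbors of $v_0$. In the coinvariants we therefore have
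\[
Tv_0\otimes x=\sum_\gamma\gamma^{-1}v_0\otimes x=p^{1-k/2}\,v_0\otimes T_px.
\]
Put $b=p^{1-k/2}a$ and $\Pi=(C/(T-b)C)\otimes W'$. By right exactness,
\[
\mathcal H(\Pi)=\mathbb M/(T_p-a)\mathbb M.
\]
By Deligne's bound, the real number $b$ has absolute value at most $2\sqrt p$, so $b\ne\pm(p+1)$. After enlarging $E$, it follows that $C/(T-b)C$ is an irreducible unramified principal series representation (see Breuil \cite[Section 3.2]{Br}). Thus Theorem \ref{thm:length} applies to $\Pi$.

Let $W_\OO\subset W'$ be the $KZ$--stable lattice of forms with coefficients in $\OO$, and let $\Theta$ be the image of $\ind W_\OO$ in $\Pi$. It is finitely generated over $\OO[G]$ and spans $\Pi$. By Lemma \ref{lem:shapiro}, the $\OO$--module $\mathcal H(\Theta)$ is finitely generated. Its rank is at most the dimension of its reduction, so
\[
2m\le\dim_E\mathcal H(\Pi)\le\dim_\F\mathcal H(\Theta/\varpi\Theta)\le\sum_\tau\dim_\F\mathcal H(\tau),
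\]
where $\tau$ runs over the Jordan--H\"older factors of $\Theta/\varpi\Theta$, with multiplicity.

Each $\tau$ is smooth, so it contains an irreducible representation $\sigma$ of $K$. Such a $\sigma$ factors through $\GL_2(\F_p)$ and has dimension at most $p$. As $\tau$ is a quotient of $\ind\sigma$, Lemma \ref{lem:shapiro} gives $\dim\mathcal H(\tau)\le pd$, and even $\dim\mathcal H(\tau)\le d$ if $\tau$ is a character. By Barthel and Livn\'e \cite{BL}, a principal series representation over $\F$ is either irreducible or has two factors, one of which is a character. It therefore contributes at most $(p+1)d$ to the sum. By Theorem \ref{thm:length} the whole sum is at most $2(p+1)d$, and so
\[
m\le(p+1)d=[\SL_2(\Z):\Gamma_0(Np)].\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} P Allen, F Calegari, \emph{Finiteness of unramified deformation rings}, Algebra Number Theory 8 (2014).

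\bibitem{BL} L Barthel, R Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994).

\bibitem{Be} L Berger, \emph{Repr\'esentations modulaires de $\GL_2(\Q_p)$ et repr\'esentations galoisiennes de dimension 2}, Ast\'erisque 330 (2010).

\bibitem{BB} L Berger, C Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).

\bibitem{Br} C Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$--adiques de $\GL_2(\Q_p)$ II}, J. Inst. Math. Jussieu 2 (2003).

\bibitem{CD} F Calegari, N\,M Dunfield, \emph{Automorphic forms and rational homology 3--spheres}, Geom. Topol. 10 (2006) 295--329.

\bibitem{CS} F Calegari, N Talebizadeh Sardari, \emph{Vanishing Fourier coefficients of Hecke eigenforms}, Math. Ann. 381 (2021); arXiv:2003.07570.

\bibitem{Ca} H Carayol, \emph{Sur les repr\'esentations $\ell$--adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

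\bibitem{CG} S Chow, A Ghitza, \emph{Distinguishing newforms}, Int. J. Number Theory 11 (2015); arXiv:1404.4508.

\bibitem{Cr} J\,E Cremona, \emph{Algorithms for modular elliptic curves}, second edition, Cambridge University Press (1997).

\bibitem{Em} M Emerton, \emph{$p$--adic $L$--functions and unitary completions of representations of $p$--adic reductive groups}, Duke Math. J. 130 (2005).

\bibitem{Fo} J-M Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. 81 (1985).

\bibitem{Gh} A Ghitza, \emph{Distinguishing Hecke eigenforms}, Int. J. Number Theory 7 (2011); arXiv:1004.4705.

\bibitem{GM} A Ghitza, A McAndrew, \emph{Experimental evidence for Maeda's conjecture on modular forms}, Tbil. Math. J. 5 (2012); arXiv:1207.3480.

\bibitem{Hi} H Hida, \emph{Iwasawa modules attached to congruences of cusp forms}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{HM} H Hida, Y Maeda, \emph{Non-abelian base change for totally real fields}, Pacific J. Math., special issue (1997) 189--217.

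\bibitem{KW} C Khare, J-P Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. 178 (2009).

\bibitem{Ki} M Kisin, \emph{Modularity of 2--adic Barsotti--Tate representations}, Invent. Math. 178 (2009).

\bibitem{Me} L Merel, \emph{Universal Fourier expansions of modular forms}, in Lecture Notes in Math. 1585, Springer (1994).

\bibitem{MS} M\,R Murty, K Sinha, \emph{Effective equidistribution of eigenvalues of Hecke operators}, J. Number Theory 129 (2009) 681--714.

\bibitem{Pa} V Pa\v{s}k\=unas, \emph{Blocks for mod $p$ representations of $\GL_2(\Q_p)$}, in London Math. Soc. Lecture Note Ser. 415 (2014); arXiv:1104.5602.

\bibitem{PT} V Pa\v{s}k\=unas, S-N Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma 9 (2021).

\bibitem{Ri} K\,A Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in Lecture Notes in Math. 601, Springer (1977).

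\bibitem{Sa} T Saito, \emph{Modular forms and $p$--adic Hodge theory}, Invent. Math. 129 (1997).

\bibitem{Sar} N\,T Sardari, \emph{Bounds on the multiplicity of the Hecke eigenvalues}, arXiv:1810.02014.

\bibitem{Sc} A\,J Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).

\bibitem{Se73} J-P Serre, \emph{Formes modulaires et fonctions z\^eta $p$--adiques}, in Lecture Notes in Math. 350, Springer (1973).

\bibitem{Se87} J-P Serre, \emph{Sur les repr\'esentations modulaires de degr\'e 2 de $\Gal(\Qbar/\Q)$}, Duke Math. J. 54 (1987).

\bibitem{Se97} J-P Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. 10 (1997).

\bibitem{St} J Sturm, \emph{On the congruence of modular forms}, in Lecture Notes in Math. 1240, Springer (1987).

\bibitem{SD} H\,P\,F Swinnerton-Dyer, \emph{On $\ell$--adic representations and congruences for coefficients of modular forms}, in Lecture Notes in Math. 350, Springer (1973).

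\bibitem{Ta} J Tate, \emph{The non-existence of certain Galois extensions of $\Q$ unramified outside 2}, in Contemp. Math. 174 (1994).

\bibitem{TW} R Taylor, A Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

\bibitem{VX} T Vilardi, H Xue, \emph{Distinguishing eigenforms of level one}, Int. J. Number Theory 14 (2018).

\bibitem{Wi} A Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995).

\end{thebibliography}

\end{document}
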